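\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sg}{\mathsf g}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Instability of localizable Euler flows]{Spectral and nonlinear instability of compactly supported localizable Euler flows in 3D}
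\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A steady Euler flow is localizable if its pressure is constant along streamlines, as in Gavrilov's construction. We prove that every nonzero smooth compactly supported localizable flow in $\R^3$ is exponentially unstable for the linearized equation, in the essential norm of each $H^s$. Nothing is assumed about symmetry, thinness or the cutoff. If the flow is axisymmetric, which is automatic when the set where it does not vanish is connected, then it has an unstable eigenvalue at every large azimuthal wave number and is nonlinearly unstable from every $H^s$ to $L^2$. This extends a theorem of Dai on essential-norm growth for one family of thin Gavrilov rings.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns steady solutions $(U,P)$ of the Euler equations
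\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla\Pi=0,\qquad \Div u=0\qquad\text{in }\R^3
\end{equation}
whose velocity $U$ is smooth and compactly supported.

\subsection{The localizable equilibria}
A steady solution is \emph{localizable} if $U\cdot\nabla P=0$. In that case $\chi(P)U$ is steady for every smooth $\chi$. Gavrilov \cite{Gav} found an axisymmetric localizable solution $(U_0,P_0)$ near a circle, with $|U_0|^2=3P_0$ and with $P_0$ having a transversally nondegenerate minimum $0$ on the circle. His compactly supported flows are $\chi(P_0)U_0$. Constantin, La and Vicol \cite{CLV} recovered such flows from the Grad--Shafranov equation, and Baldi \cite{Bal} described their particle paths in action--angle variables. Disjoint copies with different axes can be superposed.

Dai \cite[Theorem~1.1]{Dai} considered an explicit family of plateau cutoffs $\chi_\iota$ whose supports shrink to the circle as $\iota\to0$. For small $\iota$, she proved that the essential norm of the linearized evolution grows exponentially on the axisymmetric subspace of $H^s$.

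\subsection{Main results}
Let $\PP$ be the Leray projection. We write $G(t)$ for the group generated by $v\mapsto-\PP(U\cdot\nabla v+DU\,v)$ on complex divergence-free fields, and $H^\infty=\bigcap_sH^s(\R^3)$. The essential norm of an operator is its distance to the compact operators.

\begin{theorem}\label{thm:ess}
Let $U\in C_c^\infty(\R^3;\R^3)$ be a nonzero localizable steady flow. There is $\gamma_*>0$ such that
\begin{equation}\label{ess}
\|G(t)\|_{{\rm ess},H^s}\ge e^{\gamma_*t}\qquad\text{for all }t\ge0,\ s\ge0 .
\end{equation}
\end{theorem}

The next two theorems assume axisymmetry. This covers the flows of \cite{Gav,CLV} with an arbitrary cutoff. By Proposition~\ref{prop:sym}, it also holds whenever $\{U\ne0\}$ is connected.

\begin{theorem}\label{thm:eig}
Let $U$ be as in Theorem~\ref{thm:ess} and axisymmetric. There are $\gamma_0>0$ and $\alpha\in\R\setminus\{0\}$ with the following property. For every sufficiently large integer $m$ there is a nonzero divergence-free $v_m\in H^\infty$, with cylindrical components proportional to $e^{im\varphi}$, such that
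\[
G(t)v_m=e^{z_mt}v_m,\qquad \re z_m=\gamma_0+O(m^{-1/2}),\qquad \im z_m=-\alpha m+O(1).
\]
\end{theorem}

\begin{theorem}\label{thm:nl}
Let $U$ be as in Theorem~\ref{thm:eig}. There are $\gamma_1>0$ and a smooth real solution $u$ of \eqref{euler} on $(-\infty,0]$ such that, for every $s\geq0$,
\begin{equation}\label{ancient}
C^{-1}e^{\gamma_1t}\le\|u(t)-U\|_{L^2}\le\|u(t)-U\|_{H^s}\le C_se^{\gamma_1t},\qquad t\le0 .
\end{equation}
In particular, there is $\eta>0$ such that, for every $s$ and every small $\delta>0$, some smooth solution starts within $\delta$ of $U$ in $H^s$ and, after a time $O(\log\frac1\delta)$, is at $L^2$-distance at least $\eta$ from every image of $U$ under a rigid motion.
\end{theorem}

For axisymmetric perturbations we obtain Dai's conclusion without any condition on the shape of the cutoff.

\begin{corollary}\label{cor:axi}
There is $P_*>0$ such that, for $U=\chi(P_0)U_0$ with any nonzero $\chi\in C_c^\infty((0,P_*))$, the bound \eqref{ess} holds, with some $\gamma_*>0$, on the axisymmetric subspace.
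\end{corollary}

Two questions remain open. We do not prove that \emph{every} nonzero $C_c^\infty$ steady flow is unstable: nonlocalizable ones were recently constructed by Enciso and Fern\'andez \cite{EF}, and our theorems do not cover them. Also, for superpositions of rings with different axes we prove only Theorem~\ref{thm:ess}.

\subsection{Motivation of the main results}
A short wave on an invariant torus can grow exponentially only if its angular wave vector $k$ is orthogonal to the derivative $\Omega'$ of the frequency vector. Axisymmetric waves satisfy this only on special tori, and in \cite{Dai} their growth is decided by a subleading term of a small-action expansion. We allow all wave vectors, so that every torus carries an admissible $k$. The averaged amplitude equation can then be computed exactly, and it is hyperbolic wherever the speed decreases outward fast enough. Compact support forces this somewhere, provided the geometry of the tori does not degenerate too quickly at the edge. To control that geometry we show that the streamlines are elastic curves, whose parameters obey an ODE across the tori.

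To obtain eigenvalues, we fix a generic angular phase velocity and maximize the Floquet exponent over the corresponding rays. Near the maximizers, the linearized operator reduces to complex anharmonic oscillators. The maximum may be degenerate, and it may be attained several times.

\subsection{Relation to prior work}
The short-wave method is due to Friedlander and Vishik \cite{FV91,FV92} and to Lifschitz and Hameiri \cite{LH91,LH93}, who also gave instability criteria for vortex rings with swirl. Its link with the essential spectrum is in \cite{Vis,Shv}. We take the averaging at large normal covector from \cite{Dai}. The resulting criterion is a toroidal analogue of that of Leibovich and Stewartson \cite{LS}. A companion paper on nonlinear instability is announced in \cite{Dai}; we have not seen it.

Localizable flows are the isodynamic equilibria of Palumbo \cite{Pal}, which Schief \cite{Sch} related to the binormal flow. Peralta-Salas and Slobodeanu \cite{PSS} proved that analytic localizable flows in bounded domains are axisymmetric under suitable boundary conditions, completing an argument of Palumbo and Balzano. The functional dependence in Lemma~\ref{lem:tori} and the first integral $F$ in Lemma~\ref{lem:brackets} appear in \cite{PSS}. We need the smooth case and explicit formulas, so we give a full proof, using Killing fields along curves as in Langer and Singer \cite{LaS}.

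The modes of Theorem~\ref{thm:eig} are analogues of the ring modes of vortex columns, found formally in \cite{LS} and constructed by Albritton and O\.za\'nski \cite{AO}, who also deduced nonlinear instability. For columns the eigenvalue problem is an ODE; here the meridional angle does not separate. We use defect measures \cite{Ger} and an estimate of the type proved by L\'eautaud and Lerner \cite{LL}. The nonlinear step follows Grenier's scheme \cite{Gre}; see \cite{LZ} for unstable manifolds under an exponential dichotomy.

Sections~\ref{sec:geo} and~\ref{sec:freq} determine the tori and their frequencies. Section~\ref{sec:floq} finds the unstable rays. The linear results are proved in Section~\ref{sec:lin} and the nonlinear one in Section~\ref{sec:nl}. Appendix~\ref{app} contains a one-dimensional resolvent estimate.

\section{Geometry of the invariant tori}\label{sec:geo}

From now on $U$ is as in Theorem~\ref{thm:ess} and is supported in $\{|x|\le R\}$. We put $\omega=\curl U$ and let $\cD$ be a connected component of $\{U\ne0\}$.

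\begin{lemma}\label{lem:tori}
There is a smooth submersion $p$ of $\cD$ onto an interval $(p_-,p_+)$ whose level sets $\Sigma_p$ are invariant tori, such that $|U|=e^{-\phi(p)}$ and $dP=|U|^2dp$. Moreover, $\phi\to+\infty$ as $p\to p_\pm$.
\end{lemma}

\begin{proof}
Both $P$ and $|U|$ are first integrals. Hence $\{\nabla P=0\}$ is invariant. An orbit in this set is bounded and has zero acceleration, so it is a point. Thus $\nabla P\ne0$ in $\cD$.

Let $H=P+\frac12|U|^2$, so that $\nabla H=U\times\omega$ and $[U,\omega]=0$. Then $\omega\cdot\nabla P$ is a first integral, and
\[
U\cdot\nabla(U\cdot\omega)=\omega\cdot\nabla(H-2P)=-2\,\omega\cdot\nabla P .
\]
Since $U\cdot\omega$ is bounded, $\omega\cdot\nabla P=0$. Therefore $\nabla H$ is parallel to $\nabla P$, and $|U|$ is constant on each component of a level set of $P$ in $\cD$. Such a component is consequently compact. It carries a nonvanishing tangent field, so it is a torus. These tori are parametrized by a connected one-dimensional manifold on which $P$ has no critical point, that is, by an interval. We define $p$ by $dp=dP/|U|^2$. The last assertion holds because $\cD\cap\{|U|\ge\eta\}$ is compact for each $\eta>0$.
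\end{proof}

\subsection{The structure equations}
In Sections~\ref{sec:geo} and~\ref{sec:freq}, $s$ denotes arclength. The field $T=U/|U|$ satisfies $\Div T=0$ and $\nabla_TT=-\nabla p$, so it is itself a steady flow in $\cD$. Let $(T,N,B)$, $\kappa$ and $\tau$ be the Frenet frame, curvature and torsion of the streamlines. Then $\nabla p=-\kappa N$ with $\kappa>0$. Put
\[
Y=\nabla p\times T=\kappa B,\qquad Z=-N/\kappa,\qquad \cA=T\cdot\curl T .
\]
Since $T\times\curl T=\nabla p$, we have $\curl T=\cA T+Y$. Now $\Div Y=-\nabla p\cdot\curl T=0$, so $T\cA=0$, and $[T,\curl T]=0$ gives $[T,Y]=0$.

Subscripts $s$ and $w$ will denote derivatives along $T$ and $Y$. The two flows identify $\Sigma_p$ with the quotient of the $(s,w)$-plane by a lattice, and $x_w=x_s\times x_{ss}$ is the binormal flow. With $\Theta=\kappa_{ss}/\kappa-\tau^2$, differentiation gives
\begin{equation}\label{darios}
\begin{gathered}
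T_w=\kappa_sB-\kappa\tau N,\qquad N_w=\kappa\tau T+\Theta B,\\
\kappa_w=-2\kappa_s\tau-\kappa\tau_s,\qquad \tau_w=\Theta_s+\kappa\kappa_s .
\end{gathered}
\end{equation}
In terms of
\[
\rho=\kappa^2,\qquad f=\rho_s/\rho,\qquad y=2\tau-\cA,\qquad D=\partial_w+2\tau\partial_s,
\]
the last two equations imply
\begin{equation}\label{D}
D\rho=-\rho y_s,\qquad Df=-y_{ss}-fy_s,\qquad Dy=f_{ss}+ff_s+\rho_s-\cA_w .
\end{equation}

\begin{lemma}\label{lem:brackets}
We have
\begin{equation}\label{brackets}
[T,Z]=T-\frac y\rho\,Y,\qquad [Y,Z]=-\cA T+\Big(1+\frac{2\tau y-f_s}{\rho}\Big)Y .
\end{equation}
The function $\cA$ is constant on each torus, and $F=f^2+y^2+\rho$ satisfies $F_s=0$.
\end{lemma}

\begin{proof}
Since $Zp=1$, both brackets are tangent to the tori. Their $T$-components follow from $T\cdot[E,Z]=-\curl T\cdot(E\times Z)$, which is valid for $E=T$ and $E=Y$. Next,
$\cA=B\cdot\nabla_NT-N\cdot\nabla_BT=B\cdot\nabla_NT+\tau$.
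Hence $B\cdot[T,Z]=-\tau/\kappa+(\cA-\tau)/\kappa=-y/\kappa$, which proves the first formula. It follows that
\[
\nabla_ZT=\nabla_TZ-[T,Z]=\kappa^{-2}\kappa_sN+\kappa^{-1}(y-\tau)B .
\]
Differentiating $\rho=|\nabla_TT|^2$, we obtain
\[
\tfrac12Z\rho=\kappa N\cdot\big(\nabla_T\nabla_ZT-\nabla_{[T,Z]}T\big)
=\frac{\kappa_{ss}}\kappa-\frac{2\kappa_s^2}{\kappa^2}+\tau^2-2\tau y-\rho .
\]
Thus $Y\cdot[Y,Z]=-\Theta-\frac12Z\rho=\rho+2\tau y-f_s$, which proves the second formula.

The Jacobi identity $[T,[Y,Z]]=[Y,[T,Z]]$ now reads
$(y/\rho)_w+\big((2\tau y-f_s)/\rho\big)_s=0$, or equivalently $Dy+2yy_s=f_{ss}-ff_s$. By \eqref{D}, this is $F_s=\cA_w$. Since $\cA_w$ is constant along streamlines and $F$ is bounded on each torus, both sides vanish.
\end{proof}

\subsection{The rotational symmetry}
We write $\av\cdot$ for the average along a streamline and a prime for $d/dp$.

\begin{proposition}\label{prop:sym}
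The flow is axisymmetric in $\cD$. In cylindrical coordinates $(r,\varphi,x_3)$ about its axis,
\[
Y+cT=\nu\,\partial_\varphi
\]
with smooth functions $\nu(p)>0$ and $c(p)\ne0$. The function $\rho$ is periodic and nonconstant along streamlines. With $q=\av\rho$ and $S=\av{y/\rho}$,
\begin{gather}
\rho+c^2=\nu^2r^2,\qquad \rho_s^2=4\nu^2\rho-(\rho+c^2)(\rho-q)^2,\label{elastica}\\
y=c-\cA+\frac{cq}\rho,\qquad S=\frac1{2c},\qquad \cA S=1+\frac{4\nu^2-q^2}{4c^2q},\label{AS}\\
\nu'=-\frac32\nu,\qquad (c^2)'=-5c^2-\frac{4\nu^2-q^2}{q}.\label{ode}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: one streamline.} Fix a torus and put $\zeta=f+iy$. By \eqref{D}, $D\zeta=i(\zeta_{ss}+f\zeta_s+\rho_s)$. The identity $F_s=0$ says that $\re\,\bar\zeta(\zeta_s+\rho/2)=0$. Hence, where $\zeta\ne0$, there is a smooth real function $\Xi$ with
\begin{equation}\label{Xi}
\zeta_s=-\rho/2-i\,\Xi\,\zeta .
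\end{equation}
Substitution gives
\begin{equation}\label{DXi}
(D-\Xi\partial_s)\rho=0,\qquad (D-\Xi\partial_s)\zeta=\frac{(\rho\Xi)_s}{\rho}\,\zeta,\qquad F_w=2|\zeta|^2\frac{(\rho\Xi)_s}{\rho}.
\end{equation}

Let $\Gamma$ be a streamline on which $F$ attains its maximum over the torus, so that $F_w=0$ on $\Gamma$. On each maximal interval of $\Gamma$ where $\zeta\neq0$, the function $\rho\Xi$ equals a constant $j$. At an endpoint of such an interval, \eqref{Xi} gives $\zeta_s=-\rho/2\ne0$ and $\zeta_{ss}=ij/2$. Thus, unless $\zeta\equiv0$ on $\Gamma$, the zeros of $\zeta$ are isolated and $j$ is the same on all intervals. The imaginary part of \eqref{Xi} then gives $2\tau=c+j/\rho$ with a constant $c$. By \eqref{DXi}, the field $K=Y+cT$ satisfies
\begin{equation}\label{Kkill}
K\kappa=K\tau=0\qquad\text{on }\Gamma .
\end{equation}
If $\zeta\equiv0$ on $\Gamma$, then $\kappa$ and $\tau$ are constant there, and \eqref{D} gives \eqref{Kkill} with $c=2\tau$.

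\emph{Step 2: one torus.} Put
\[
\mathbf w=(\Theta+c\tau)T-\kappa_sN+(c-\tau)\kappa B .
\]
By \eqref{darios}, $K_s=\mathbf w\times T$ and $\mathbf w_s=(K\tau)T+(K\kappa)B$. So $K$ agrees on $\Gamma$ with a Killing field $K_0$ of $\R^3$ with angular velocity $\mathbf w$. If $\Gamma$ is dense, then $K=K_0$ on the torus.

Otherwise all streamlines on the torus are closed and have the same length. Take $\Gamma=\{w=0\}$. Then $x(s,w)$ and $e^{wK_0}x(s-cw,0)$ are two periodic solutions of the binormal flow with the same initial curve. The difference $V=T-\tilde T$ of their tangents satisfies $V_w=T\times V_{ss}+V\times\tilde T_{ss}$, whence $|\frac d{dw}\|V\|_{H^1}^2|\le C\|V\|_{H^1}^2$. The two solutions therefore coincide, and again $K=K_0$ on the torus.

As $K_0$ has bounded orbits, it is a rotation: $K=\nu\partial_\varphi$ and $\mathbf w=\nu e_3$ with $\nu>0$. It commutes with $T$ and is nowhere parallel to it, so the rotations of $\Gamma$ cover the torus. Also $\rho+c^2=|K|^2=\nu^2r^2$. Hence $\rho$ is periodic and nonconstant along streamlines. This excludes the case $\zeta\equiv0$, and on the whole torus we have
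\begin{equation}\label{tw}
2\tau=c+j/\rho,\qquad f_s=-\rho/2+jy/\rho .
\end{equation}

Averaging the second identity gives $jS=q/2$, so $j\ne0$. The relation $\mathbf w\cdot K=0$ reads $c\nu\,e_3\cdot T=(j-c\rho)/2$. Its average gives $j=cq$. Therefore $c\ne0$, $S=1/(2c)$, and
\[
2\mathbf w=(q-\rho)T-2\kappa_sN+c\kappa^{-1}(\rho-q)B .
\]
Taking the norm proves \eqref{elastica}. Now insert \eqref{elastica} and $y=c-\cA+cq/\rho$ into $F$. The result is a constant plus
\[
\rho^{-1}\big(4\nu^2-q^2+2c^2q+2cq(c-\cA)\big).
\]
This coefficient of $\rho^{-1}$ must vanish, which completes \eqref{AS}.

\emph{Step 3: neighboring tori.} The function $c=-\rho_w/\rho_s$, evaluated where $\rho_s\neq0$, is smooth in $p$. Hence so is the Killing field $K_p$ associated with $\Sigma_p$. On $\Sigma_p$,
\[
0=\Div\big(Y+c(p)T\big)=\partial_pK_p\cdot\nabla p .
\]
Thus $\partial_pK_p$ is a Killing field tangent to the torus $\Sigma_p$, and so it is a multiple of $K_p$. The axis is therefore independent of $p$, and $[K,Z]=-(\nu'/\nu)K$. On the other hand, \eqref{brackets} and \eqref{tw} give
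\[
[K,Z]=(c-\cA-c')T+\tfrac32Y .
\]
Hence $\nu'=-\frac32\nu$ and $c'=-\cA-c/2$. Together with \eqref{AS}, this is \eqref{ode}.
\end{proof}

A reflection reverses the sign of $c$. When studying a single component, we may therefore assume $c>0$.

\section{The action--angle chart and the frequency profile}\label{sec:freq}

The meridional part of $T$ does not vanish. Let $\sigma$ be the meridional angle, measured from a smooth transversal, for which $T\sigma$ is constant on each torus. Let $\beta$ be $\varphi$ plus a periodic function of $(\sigma,p)$, chosen so that $T\beta$ is constant on each torus. With $\theta=(\sigma,\beta)$, we then have
\[
U=\Omega(p)\cdot\partial_\theta,\qquad \Omega=(\Omega_1,\Omega_2),\qquad\partial_\beta=\partial_\varphi .
\]
For Gavrilov's flow this is Baldi's chart, with the tori relabeled. The fields $T$ and $Y$ have constant coefficients on each torus, and we identify such fields with vectors in $\R^2$.

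\begin{lemma}\label{lem:freq}
Let $g=e^\phi/\nu$. There are a constant $\vartheta_0\neq0$ and a function $\vartheta$ with $\vartheta'=1/(2c)$ such that
\begin{equation}\label{Omega}
\Omega=g^{-1}(\vartheta_0,\vartheta),\qquad \Omega'=e^{-\phi}\big(-(1+\phi')T+SY\big).
\end{equation}
In particular, $\Omega'\ne0$.
\end{lemma}

\begin{proof}
Write $T=\hat\Omega\cdot\partial_\theta$ and $\partial_p=Z+a_1T+a_2Y$. By \eqref{brackets},
\[
-\hat\Omega'=[T,\partial_p]=(1+Ta_1)T+(Ta_2-y/\rho)Y .
\]
Averaging gives $\hat\Omega'=-T+SY=-\frac32T+\frac\nu{2c}\partial_\beta$. By \eqref{ode}, $(\hat\Omega/\nu)'=(0,\frac1{2c})$. It remains to use $\Omega=e^{-\phi}\hat\Omega$.
\end{proof}

The tori may degenerate as $p\to p_+$. The next lemma limits how fast this can happen.

\begin{lemma}\label{lem:edge}
We have $p_+<\infty$. Fix $p_0\in(p_-,p_+)$. On $[p_0,p_+)$, the functions $\nu$, $1/\nu$, $q$, $1/q$, $c$ and $\vartheta$ are bounded.
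\end{lemma}

\begin{proof}
Averaging $(x\cdot T)_s=1+\kappa\,x\cdot N$ gives $1\le R\av\kappa$. With \eqref{elastica}, this yields
\[
R^{-2}\le q\le q+c^2\le\nu^2R^2 .
\]
Since $\nu$ is a constant multiple of $e^{-3p/2}$, all the assertions follow except the one on $\vartheta$.

We claim that there are $c_0,c_1>0$ such that $4\nu^2-q^2\ge c_1$ whenever $p\geq p_0$ and $c\le c_0$. If not, there is a sequence of tori with $c\to0$, $\nu\to\nu_*>0$ and $q\to q_*\ge2\nu_*$. The cubic in \eqref{elastica} has roots $-\rho_0<0<\rho_1<\rho_2$, which tend to $0$, $q_*-2\nu_*$ and $q_*+2\nu_*$. Substitute $2\rho=\rho_1+\rho_2+(\rho_2-\rho_1)\cos\psi$. The identity $\av\rho=q$ becomes
\[
\int_0^\pi\frac{\rho-q}{\sqrt{\rho+\rho_0}}\,d\psi=0 .
\]
The integrands are uniformly bounded above. Fatou's lemma gives
\[
0\le\int_0^\pi\frac{2\nu_*\cos\psi}{\sqrt{q_*+2\nu_*\cos\psi}}\,d\psi<0,
\]
which proves the claim.

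By \eqref{ode}, there is now $c_2>0$ such that $(c^2)'\le-c_2$ whenever $c\le c_0$. Since $c$ stays positive up to $p_+$, we get $c^2\ge\min\{c_0^2,\,c_2(p_+-p)\}$. Hence $\vartheta'=1/(2c)$ is integrable.
\end{proof}

\section{Floquet growth for the bicharacteristic--amplitude system}\label{sec:floq}

Short waves are governed by the system \cite{FV91,LH91}
\begin{equation}\label{bas}
\dot x=U,\qquad\dot\xi=-DU^{\mathsf T}\xi,\qquad \dot a=\sa(x,\xi)a,\qquad
\sa=\Big(2\frac{\xi\otimes\xi}{|\xi|^2}-\mathrm{Id}\Big)DU .
\end{equation}
We allow all $a\in\mathbb C^3$ and denote the solution operator by $\mathscr U(t;x,\xi)$. It depends only on the line spanned by $\xi$. The quantity $a\cdot\xi$ is conserved. When it vanishes, $b=\xi\times a$ satisfies
\begin{equation}\label{beq}
\dot b=DU\,b+(\omega\cdot\xi)a,\qquad a=-\xi\times b/|\xi|^2 .
\end{equation}

In the chart, write $\xi=k\cdot d\theta+\ell\,dp$. Then $k$ is constant and $\dot\ell=-k\cdot\Omega'$. If $k\cdot\Omega'=0$, the amplitude equation is periodic in the cylindrical frame, with period $t_*=2\pi/|\Omega_1|$. Since $\operatorname{tr}\sa=-2\frac d{dt}\log|\xi|$, its Floquet multipliers are $1$ and a pair with product $1$, the pair acting on $\xi^\perp$. We call the ray \emph{hyperbolic} if one multiplier has modulus greater than $1$.

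\subsection{The averaged generator}

\begin{proposition}\label{prop:avg}
Suppose that, on a given torus,
\begin{equation}\label{crit}
\phi'\ge-\tfrac32\qquad\text{and}\qquad \mu:=\phi'^2-1-\cA S>0 .
\end{equation}
Define $k$ by $k\cdot T=S$ and $k\cdot Y=1+\phi'$. Then $k\cdot\Omega'=0$, and the ray with $\xi=dp+\varepsilon\,k\cdot d\theta$ is hyperbolic for all small $\varepsilon\ne0$.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{Omega}. Since $\omega=e^{-\phi}(\cA T+(1-\phi')Y)$, we have $\omega\cdot\xi=-\varepsilon e^{-\phi}\mu$. Write $b=b_1T+b_2Y+b_3\partial_p$. The constraint $b\cdot\xi=0$ and the second formula in \eqref{beq} give
\[
b_3=-\varepsilon\big(Sb_1+(1+\phi')b_2\big),\qquad a=b_2T-\rho^{-1}b_1Y+O(\varepsilon|b|).
\]
The fields $T$ and $Y$ commute with $U$, and $[U,\partial_p]=-\Omega'$. Therefore \eqref{beq} becomes
\[
\frac d{dt}\binom{b_1}{b_2}=\big(\varepsilon e^{-\phi}\mathsf K+O(\varepsilon^2)\big)\binom{b_1}{b_2},\qquad
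\mathsf K=\begin{pmatrix}(1+\phi')S&(1+\phi')^2-\mu\\ \mu/\rho-S^2&-(1+\phi')S\end{pmatrix}.
\]
The monodromy is $\mathrm{Id}+\varepsilon e^{-\phi}t_*\av{\mathsf K}+O(\varepsilon^2)$. The matrix $\av{\mathsf K}$ is trace-free, and
\[
-\det\av{\mathsf K}=\mu\big[(2\phi'+2+\cA S)\av{\rho^{-1}}+S^2\big].
\]
By \eqref{AS}, $S=(c-\cA)\av{\rho^{-1}}+cq\av{\rho^{-2}}$. Multiplying this by $S=1/(2c)$ and substituting, we find
\begin{equation}\label{det}
-\det\av{\mathsf K}=\mu\Big[(2\phi'+3)\av{\rho^{-1}}+\tfrac12\big(\av\rho\av{\rho^{-2}}-\av{\rho^{-1}}\big)\Big].
\end{equation}
As $\rho$ is nonconstant, $\av\rho\av{\rho^{-2}}\ge\av\rho\av{\rho^{-1}}^2>\av{\rho^{-1}}$. Thus \eqref{det} is positive under \eqref{crit}. So $\av{\mathsf K}$ has real nonzero eigenvalues of opposite signs, and the ray is hyperbolic for small $\varepsilon\neq0$.
\end{proof}

\subsection{Unstable tori}
We regard $g$ as a function of $\vartheta$.

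\begin{proposition}\label{prop:unst}
Every component $\cD$ contains an open interval of tori on which \eqref{crit} holds, $g_\vartheta>0$ and $g_{\vartheta\vartheta}>0$.
\end{proposition}

\begin{proof}
By \eqref{AS} and Lemma~\ref{lem:edge}, there is $C>0$ with $1+\cA S\le C^2/c^2$ on $[p_0,p_+)$. Also $g_\vartheta/g=2c(\phi'+\frac32)$. Put $C_1=2C+3\sup_{[p_0,p_+)} c$. Wherever $g_\vartheta>C_1g$, we have $\phi'>C/c$, and so \eqref{crit} holds.

As $p\to p_+$, the function $g$ tends to infinity while $\vartheta$ stays bounded. By Gronwall's inequality, $g_\vartheta-C_1g$ is not bounded above. Hence there is a point where this function and its $\vartheta$-derivative are both positive. Near that point, $g_{\vartheta\vartheta}>C_1g_\vartheta>0$.
\end{proof}

\subsection{The remaining rays}
Let $\Lambda(x,\xi)=\limsup_{t\to\infty}t^{-1}\log\|\mathscr U(t;x,\xi)\|$. Suppose that $\Lambda<\gamma$ at every point of a compact invariant set $\mathcal S\subset\R^3\times S^2$. Then there are $t_1>0$ and $\gamma'<\gamma$ such that
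\begin{equation}\label{unif}
\|\mathscr U(t_1)\|<e^{\gamma't_1}\qquad\text{on a neighborhood of }\mathcal S .
\end{equation}
Indeed, cover $\mathcal S$ by finitely many open sets, on each of which such a bound holds at some time, and concatenate along orbits. In particular, $\Lambda<\gamma$ on every orbit that eventually stays in that neighborhood.

\begin{lemma}\label{lem:neutral}
We have $\Lambda(x,\xi)\le0$ unless $U(x)\ne0$, $k\ne0$ and $k\cdot\Omega'=0$. For each $\gamma>0$, we have $\Lambda<\gamma$ wherever $|U|$ is small enough. On every ray, $\log|\xi(t)|=O(\log t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
If $k=0$, then $\omega\cdot\xi=0$, so $b_1$ and $b_2$ are constant. Since $a\cdot\xi$ is conserved, $\mathscr U$ grows at most linearly. If $k\cdot\Omega'\neq0$, the direction of $\xi$ approaches the set $\{k=0\}$, and \eqref{unif} applies for every $\gamma>0$.

At a zero of $U$, put $M=DU$. Then $M^2=-\nabla^2P$ is symmetric, and the quadratic terms of $U\cdot\nabla P=0$ give $Mx\cdot M^2x=0$ for all $x$. So $M$ is skew on its range. If $M^2\ne0$, this range is a plane, and $M^2$ has the same range and kernel as $M$. These are orthogonal, so $M$ is skew. Then $|\xi|$ is constant, and so is $|a|$ for $a\perp\xi$. If $M^2=0$, the direction of $\xi(t)=\xi(0)-tM^{\mathsf T}\xi(0)$ converges to an element of $\ker M^{\mathsf T}$, where $\sa=-M$ is nilpotent. In both cases $\Lambda\le0$.

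The second assertion follows from \eqref{unif} and the invariance of $|U|$. The third is clear from these descriptions of $\xi(t)$.
\end{proof}

\section{Instability of the linearized Euler equation}\label{sec:lin}

\subsection{Growth of the essential norm}
We use the standard geometric-optics bound \cite{Vis,Shv}. For any solution of \eqref{bas} with $0\neq a\perp\xi$,
\begin{equation}\label{wkb}
\|G(t)\|_{{\rm ess},H^s}\ge\frac{|\xi(t)|^s|a(t)|}{|\xi(0)|^s|a(0)|},\qquad t\geq0,\ s\ge0 .
\end{equation}
If $U$ is axisymmetric and the ray lies on an invariant torus with $k_2=0\ne k_1$, the bound also holds on the axisymmetric subspace. For the setting of $\R^3$, see \cite[Lemma~5.1 and Propositions~5.2, 5.3]{Dai}, whose proofs do not use the form of the cutoff.

\begin{proof}[Proof of Theorem~\ref{thm:ess}]
Propositions~\ref{prop:avg} and~\ref{prop:unst} provide a hyperbolic ray, with Floquet exponent $\gamma_*>0$. For the growing Floquet solution, $\log(|\xi|^s|a|)-\gamma_*t$ is periodic. Start the ray at a minimum of this periodic function and apply \eqref{wkb}.
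\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:axi}]
Here $T=\pm U_0/|U_0|$ and $dp=dP_0/(3P_0)$, so $q$ and $\nu$ do not depend on $\chi$. By \eqref{ode}, $\nu$ is a constant multiple of $P_0^{-1/2}$. On the other hand, $\rho=|\nabla P_0|^2/(3P_0)^2$ is comparable to $P_0^{-1}$ near the circle. Choose $P_*$ so that $q\ge2\nu$ when $P_0<P_*$. Then $\cA S\le1$ by \eqref{AS}.

On any component, $g$ tends to infinity at both ends, so it has a critical point. There $\phi'=-\frac32$ and $\mu\ge\frac14$, so \eqref{crit} holds. Moreover, $\nu k_2=k\cdot(Y+cT)=\phi'+\frac32=0$. We conclude as before, using the axisymmetric form of \eqref{wkb}.
\end{proof}

\subsection{The spectrum at a fixed wave number}
For the rest of the paper, $U$ is axisymmetric. On fields that need not be divergence free, define
\[
\cL=-U\cdot\nabla+\sA,\qquad \sA=(\mathrm{Id}-2\PP)DU .
\]
The bounded operator $\sA$ has principal symbol $\sa$. On divergence-free fields $\cL$ is the generator of $G(t)$, because the bracket $[U,v]$ is then divergence free. In general, $\Div\cL v=-U\cdot\nabla\Div v$. Hence, if $\re z>0$, $v\in H^\infty$ and $(z-\cL)v$ is divergence free, then so is $v$.

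Let $H^s_m$ be the subspace of $H^s(\R^3;\mathbb C^3)$ of fields whose cylindrical components are proportional to $e^{im\varphi}$. It is invariant under $\cL$.

We recall two facts from \cite{Ger}. A weakly null sequence in $L^2$ has, after extraction, a microlocal defect measure, which is a nonnegative Hermitian matrix measure on $\R^3\times S^2$. If a scalar first-order differential operator maps the sequence to a locally bounded one, then the measure is supported in the characteristic set of that operator.

\begin{lemma}\label{lem:defect}
Let $s\geq 0$. Suppose that $\|v_n\|_{H^s}=1$, that $v_n\rightharpoonup0$ and $(z_n-\cL)v_n\to0$ in $H^s$, and that $\re z_n\to\gamma>0$. Then the defect measure of $\av D^sv_n$ is not supported in any closed invariant set on which $\Lambda<\gamma$.
\end{lemma}

\begin{proof}
If $\chi\in C_c^\infty$ equals $1$ near the support of $U$, then $(1-\chi)\sA$ is compact, and so $(1-\chi)v_n\to0$. The defect measure $\mathsf m$ therefore has mass $1$ and lies over $\{|x|\le R\}$. Conjugation by $\av D^s$ adds $s\frac d{dt}\log|\xi|$ to the symbol $\sa$. By Lemma~\ref{lem:neutral}, this does not change $\Lambda$. The argument is thus the same for all $s$, and we write it for $s=0$.

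Suppose that $\mathsf m$ is supported in a compact invariant set $\mathcal S$ on which $\Lambda<\gamma$. With $t_1$ and $\gamma'$ from \eqref{unif}, define the positive definite symbol of order zero
\begin{equation}\label{lyap}
\sg=\int_0^{t_1}e^{-2\gamma't}\,\mathscr U(t)^*\mathscr U(t)\,dt .
\end{equation}
Its derivative along rays satisfies, on $\mathcal S$,
\[
\dot\sg+\sg\sa+\sa^*\sg=2\gamma'\sg-\mathrm{Id}+e^{-2\gamma't_1}\mathscr U(t_1)^*\mathscr U(t_1)\le2\gamma'\sg .
\]
Let $\mathsf G$ be a self-adjoint quantization of $\sg$. The left side is the principal symbol of $\mathsf G\cL+\cL^*\mathsf G$. Passing to the limit in $2\re\av{\mathsf G\cL v_n,v_n}$ gives $\gamma\int\operatorname{tr}(\sg\,d\mathsf m)\le\gamma'\int\operatorname{tr}(\sg\,d\mathsf m)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:fred}
If $\re z>0$, then $z-\cL$ is Fredholm of index zero on $H^s_m$ for all $m\in\mathbb Z$ and $s\ge0$. Its kernel lies in $H^\infty$.
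\end{lemma}

\begin{proof}
Consider a normalized weakly null sequence in $H^s_m$ with $(z-\cL)v_n\to0$. Both $U\cdot\nabla v_n$ and $\partial_\varphi v_n$ are bounded. The defect measure is therefore supported in the invariant set $\{\xi\cdot U=\xi\cdot\partial_\varphi=0\}$. On this set $U=0$ or $k=0$, so $\Lambda\le0$. By Lemma~\ref{lem:defect}, no such sequence exists. Thus $z-\cL$ has closed range and finite-dimensional kernel. Its index is constant in the half-plane $\re z>0$, and it vanishes for large $z$.

When $s$ increases, the dimension of the kernel cannot increase. By density, the dimension of the cokernel cannot decrease. Since the two are equal, the kernel does not depend on $s$.
\end{proof}

\subsection{Unstable eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
\emph{Step 1: choice of the phase velocity.}
For $\alpha\ne0$, put $W=(\Omega_2-\alpha)/\Omega_1$. On each of the countably many components, Lemma~\ref{lem:freq} gives $W=(\pm\vartheta-\alpha g)/\vartheta_0$, where the sign records the orientation of $\varphi$. The critical points of $W$ solve $\pm g_\vartheta=1/\alpha$. By Sard's theorem and Proposition~\ref{prop:unst}, we can fix $\alpha$ so that all of them are nondegenerate and at least one satisfies \eqref{crit}.

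Consider the closed invariant set
\[
\mathcal S_\alpha=\{(x,\xi):\ \xi\cdot(U-\alpha\partial_\varphi)=0\}.
\]
Over a torus it is given by $k=k_2(-W,1)$, and then $k\cdot\Omega'=k_2\Omega_1W'$. By Lemma~\ref{lem:neutral}, $\Lambda$ can be positive on $\mathcal S_\alpha$ only over the critical tori of $W$. Moreover, it exceeds a given positive level over only finitely many of them, since they are isolated in $\{U\neq0\}$.

Near a critical torus, replace $p$ by a Morse coordinate $X$, $|X|<\delta_0$, in which $W=W_0\pm X^2$. Let $\gamma(\ell)\ge0$ be the largest Floquet exponent of the ray at $X=0$ with
\[
\xi=-W_0\,d\sigma+d\beta+\ell\,dX .
\]
The function $\gamma$ is continuous, is real analytic where it is positive, and tends to $0$ as $|\ell|\to\infty$. Let $\gamma_0$ be the maximum of $\gamma$ over all $\ell$ and all critical tori. By Proposition~\ref{prop:avg}, $\gamma_0>0$. It is attained on finitely many tori, which we call \emph{maximal}, and at finitely many points $\ell_j$. At each of these,
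\[
\gamma(\ell)=\gamma_0-\varkappa_j(\ell-\ell_j)^{2d_j}\big(1+O(\ell-\ell_j)\big),\qquad\varkappa_j>0,\quad d_j\in\mathbb N .
\]
Number the maximizers so that $d:=d_1$ is the largest of the $d_j$, and put
\[
h=1/m,\qquad \epsilon=h^{d/(d+1)},\qquad z=-i\alpha m+\hat z .
\]
Note that $h\ll\epsilon\le h^{1/2}$. Throughout, $m$ is large, $\hat z=O(1)$ and $\re\hat z=\gamma_0+O(\epsilon)$. All norms are $L^2$ norms.

\emph{Step 2: away from the maximal tori.}
Suppose that $v\in L^2_m$ vanishes in a fixed invariant neighborhood of the maximal tori. Then
\begin{equation}\label{outer}
\|v\|\le C\|(z-\cL)v\| .
\end{equation}
Otherwise there is a normalized sequence with $m\to\infty$ and $(z-\cL)v\to0$. It is weakly null, and $(U-\alpha\partial_\varphi)\cdot\nabla v$ is bounded. Its defect measure lies in the part of $\mathcal S_\alpha$ outside the neighborhood, where $\Lambda<\gamma_0$. This contradicts Lemma~\ref{lem:defect}.

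If $\chi$ is a smooth compactly supported function of $X$, then
\begin{equation}\label{comm}
\|[\cL,\chi]v\|\le C_\chi h\|v\|,\qquad v\in L^2_m .
\end{equation}
Indeed, $[\cL,\chi]=-2[\PP,\chi]DU$, the operator $[\PP,\chi]$ maps $H^{-1}$ to $L^2$, and $\|DU\,v\|_{H^{-1}}\le Ch\|v\|$ because $DU\,v$ has compact support and wave number $m$.

\emph{Step 3: freezing the coefficients.}
Let $v\in L^2_m$ be supported in $\{|X|\le\delta_0/2\}$ near one maximal torus. Write its cylindrical components as $e^{im\beta-in\sigma}u(\sigma,X)$, where $n$ is an integer nearest to $mW_0$. The norms of $v$ and $u$ are comparable. Let $\Omega_1^0=\Omega_1|_{X=0}$, and write the amplitude equation of the above ray, in the cylindrical frame, as $\Omega_1^0\partial_\sigma a=\sa_0(\sigma,\ell)a$. On $L^2(\mathbb T\times\R;\mathbb C^3)$, define
\[
\cM=\Omega_1^0\big(\partial_\sigma+i(mW_0-n)\pm iX^2/h\big)+\hat z-\sa_0(\sigma,hD_X).
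\]
We claim that
\begin{equation}\label{freeze}
\begin{aligned}
\|\cM u\|&\le C\big(\|(z-\cL)v\|+\|Xu\|+h\|u\|\big),\\
\|(z-\cL)v\|&\le C\big(\|\cM u\|+\|Xu\|+h\|u\|\big).
\end{aligned}
\end{equation}

In the variable $u$, the operator $z+U\cdot\nabla$ is exactly
$\Omega_1\big(\partial_\sigma+i(mW_0-n)\pm iX^2/h\big)+\hat z$,
plus the matrix that accounts for the rotation of the frame. At wave number $m$, the operator $-h^2\Delta$ is semiclassically elliptic in $(\sigma,X)$, with symbol $|\xi|^2$ evaluated at $\xi_\beta=1$. Replace its inverse by a compactly supported parametrix \cite{Zw}. This changes $\nabla\Delta^{-1}\Div$ by $O(h)$ on fields supported in the chart, since $\|\psi/r\|\le h\|\nabla\psi\|$ for scalars $\psi$ of wave number $m$. So, up to $O(h)$ in norm, $\sA$ acts on $u$ as the semiclassical operator with symbol $\sa$ evaluated at
\[
\xi=(\xi_\sigma-W_0)\,d\sigma+d\beta+\ell\,dX .
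\]
This symbol is bounded with all its derivatives.

Multiply $z-\cL$ by $\Omega_1^0/\Omega_1$ in the chart. The result differs from $\cM$, up to $O(h)$, by an operator with symbol $\mathsf b_1X+\mathsf b_2\xi_\sigma$. By Taylor's formula, $\mathsf b_1$ and $\mathsf b_2$ are bounded with all their derivatives. By the Calder\'on--Vaillancourt theorem, this difference applied to $u$ is at most
$C(\|Xu\|+\|hD_\sigma u\|+h\|u\|)$.
Finally, solving either equation for $\partial_\sigma u$ gives
\[
\|hD_\sigma u\|\le C\big(\|X^2u\|+h\|u\|+h\min\{\|\cM u\|,\|(z-\cL)v\|\}\big).
\]
This proves \eqref{freeze}.

\emph{Step 4: reduction to scalar operators.}
Take the semiclassical Fourier transform in $X$, so that $hD_X=\ell$ and $X=ih\partial_\ell$. For any matrix $\mathsf b(\sigma,\ell)$ with bounded derivatives,
\begin{equation}\label{X2}
\|[X^2/h,\mathsf b]u\|\le C\big(\|Xu\|+h\|u\|\big).
\end{equation}
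Near $\ell_j$ the three multipliers are distinct. Floquet's theorem gives a column $e_j(\sigma,\ell)$ and a row $\pi_j(\sigma,\ell)$, smooth and $2\pi$-periodic in $\sigma$, with $\pi_je_j=1$, such that
\[
(\Omega_1^0\partial_\sigma-\sa_0)\,e_j=e_j\,\mathcal N_j,\qquad
\pi_j\,(\Omega_1^0\partial_\sigma-\sa_0)=\mathcal N_j\,\pi_j
\]
as operators. Here $\mathcal N_j=\Omega_1^0\partial_\sigma-\gamma(\ell)-i\theta_j$, and $\theta_j\in\{0,\pi/t_*\}$ depends on the sign of the multiplier.

Choose cutoffs $0\le\psi_j(\ell)\le1$ with small disjoint supports, equal to $1$ near $\ell_j$. Extend $V_j=\gamma_0-\gamma$ from the support of $\psi_j$ to a smooth function comparable to $\min\{1,|\ell-\ell_j|^{2d_j}\}$. With $b_j=\pm\Omega_1^0$, put
\[
u_j=\psi_j\pi_ju,\qquad
\cM_j=\Omega_1^0\big(\partial_\sigma+i(mW_0-n)\big)-i\theta_j-ib_jh\partial_\ell^2+V_j+\hat z-\gamma_0 .
\]
By \eqref{X2},
\begin{equation}\label{scal}
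\|\cM_ju_j\|\le C\big(\|\cM u\|+\|Xu\|+h\|u\|\big).
\end{equation}

Sums over $j$ will run over the maximizers on the given torus. The matrix $\tilde\sa=\sa_0-\gamma_0\sum_j\psi_je_j\pi_j$ is smooth in $\ell$ on the projective line $\R\cup\{\infty\}$, and all its Floquet exponents are less than $\gamma_0$. Formula \eqref{lyap}, applied to its solution operator, gives a uniformly positive matrix $\sg(\sigma,\ell)$ with bounded derivatives such that
\[
\Omega_1^0\partial_\sigma\sg+\sg\tilde\sa+\tilde\sa^*\sg\le2\gamma'\sg,\qquad\gamma'<\gamma_0 .
\]
Pair $\cM u+\gamma_0\sum_je_ju_j$ with $\sg u$, take the real part, and use \eqref{X2}. If $u$ is supported in $\{|X|\le\delta\}$ and $\delta$ is small, the error $C(\|Xu\|+h\|u\|)\|u\|$ is absorbed. We obtain
\begin{equation}\label{damp}
\|u\|\le C\|\cM u\|+C\sum_j\|u_j\| .
\end{equation}
Let $X_\delta$ be a smooth function of $X$ that equals $X$ for $|X|\le\delta$, is constant for $X\ge2\delta$ and for $X\le-2\delta$, and satisfies $|X_\delta|\le\min\{|X|,2\delta\}$. Its commutators with $\cM$ and $\psi_j\pi_j$ are $O_\delta(h)$. Applying \eqref{damp} to $Xu=X_\delta u$ gives
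\begin{equation}\label{dampX}
\|Xu\|\le C\delta\|\cM u\|+C\sum_j\|X_\delta u_j\|+C_\delta h\|u\| .
\end{equation}
Constants without a subscript do not depend on $\delta$.

\emph{Step 5: a resolvent bound on a circle.}
Set
\[
\hat z=\gamma_0-i\big(\Omega_1^0(mW_0-n)-\theta_1\big)-\epsilon\lambda,
\]
where $\Omega_1^0$, $W_0$ and $n$ belong to the torus of the first maximizer. On each Fourier mode in $\sigma$, the operator $\cM_j$ acts as
\[
\cT_E-\epsilon\lambda,\qquad \cT_E=-ib_jh\partial_\ell^2+V_j+iE .
\]
Here $E$ runs over a real arithmetic progression whose step does not depend on $m$. Let $E_{j,m}$ be its element of least modulus, so that $E_{1,m}=0$.

When $d_j=d$, the substitution $\ell=\ell_j+h^{1/(2d+2)}t$ turns $\epsilon^{-1}\cT_0$, to leading order, into
\[
\mathcal H_j=-ib_j\partial_t^2+\varkappa_jt^{2d}.
\]
This operator has compact resolvent. It also has an eigenvalue. Indeed, the ground state $\Psi_0$ of $-\partial_t^2+t^{2d}$ is entire, and it decays rapidly along all rays with $|\arg(\pm t)|<\pi/(2d+2)$; see \cite{Sib}. Choose $\varsigma$ with $\varsigma^{2d+2}=\varkappa_1/(ib_1)$ and $|\arg\varsigma|=\pi/(4d+4)$. Then $\Psi(t)=\Psi_0(\varsigma t)$ is a Schwartz eigenfunction of $\mathcal H_1$. Call its eigenvalue $\lambda_1$.

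Suppose that, for infinitely many $m$, the operator $\cL$ on $L^2_m$ has no eigenvalue with $|\lambda-\lambda_1|<1$. Pass to a subsequence along which each $E_{j,m}/\epsilon$ has a limit $E_j\in[-\infty,\infty]$. Choose a circle $\mathcal C$ about $\lambda_1$, of radius less than $1$, that avoids the spectrum of $\mathcal H_j+iE_j$ whenever $d_j=d$ and $E_j$ is finite. We claim that, for large $m$ in the subsequence,
\begin{equation}\label{model}
\epsilon\|f\|\le C\|\cM_jf\|,\qquad\lambda\in\mathcal C .
\end{equation}
If not, there are functions $f(\ell)$ with $\|f\|=1$ and $(\cT_E-\epsilon\lambda)f=o(\epsilon)$. Then $\cT_Ef=O(\epsilon)$. Estimate \eqref{A1} forces $d_j=d$ and $E=O(\epsilon)$, so $E=E_{j,m}$ and $E_j$ is finite. After rescaling, the real and imaginary parts of $\av{\cT_Ef,f}$ bound $\int\min\{\epsilon^{-1},t^{2d}\}|f|^2\,dt$ and $\|\partial_tf\|$. A subsequence therefore converges in $L^2$ to an eigenfunction of $\mathcal H_j+iE_j$ with eigenvalue on $\mathcal C$. This contradiction proves \eqref{model}.

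By \eqref{A2} and \eqref{model}, $\|X_\delta u_j\|\le\eta\|\cM_ju_j\|$, where $\eta$ is as small as we like when $\delta$ and $h$ are small. Insert this and \eqref{scal} into \eqref{dampX}, and absorb the term $C\eta\|Xu\|$. We get
\[
\|Xu\|\le C(\delta+\eta)\|\cM u\|+C_\delta h\|u\| .
\]
Fix $\delta$ so small that this can be absorbed in \eqref{freeze}. Then
\[
\|\cM u\|+\|Xu\|\le C\|(z-\cL)v\|+C_\delta h\|u\| .
\]
Since $h\ll\epsilon$, estimates \eqref{damp}, \eqref{model} and \eqref{scal} now yield
\begin{equation}\label{res}
\epsilon\|v\|\le C\|(z-\cL)v\|,\qquad \lambda\in\mathcal C,
\end{equation}
for $v$ supported within $\delta$ of a maximal torus.

A general $v\in L^2_m$ in the domain of $\cL$ is split by cutoffs in $X$ into such pieces and one piece to which \eqref{outer} applies. By \eqref{comm}, the commutators contribute $O(h)\|v\|$, which is absorbed. So \eqref{res} holds for all $v$. By our supposition and Lemma~\ref{lem:fred}, the resolvent is holomorphic on and inside $\mathcal C$. The maximum principle extends \eqref{res} to $\lambda=\lambda_1$.

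\emph{Step 6: a quasimode.}
Take $\lambda=\lambda_1$ and
\[
u=e_1(\sigma,\ell)\,\psi_1(\ell)\,\Psi\big(h^{-1/(2d+2)}(\ell-\ell_1)\big).
\]
Then $\|Xu\|\le Ch^{1-1/(2d+2)}\|u\|=o(\epsilon)\|u\|$. The equation for $\Psi$, Taylor's formula for $V_1$, and \eqref{X2} give $\|\cM u\|=o(\epsilon)\|u\|$. Multiplying $u$ by a fixed cutoff in $X$, equal to $1$ near $0$, preserves both bounds. By \eqref{freeze}, the corresponding field satisfies $\|(z-\cL)v\|=o(\epsilon)\|v\|$. This contradicts \eqref{res}.

Hence, for every large $m$, there is an eigenvalue $z_m$ with $|\lambda-\lambda_1|<1$. It has the stated asymptotics. By Lemma~\ref{lem:fred}, its eigenfunction lies in $H^\infty$, and is therefore divergence free.
\end{proof}

\section{Nonlinear instability}\label{sec:nl}

\begin{proof}[Proof of Theorem~\ref{thm:nl}]
Let $\bar\gamma$ be the supremum of the real parts of the eigenvalues of $\cL$ on all the spaces $L^2_m$. By Theorem~\ref{thm:eig} and the skew-symmetry of $U\cdot\nabla$, we have $0<\bar\gamma\le\|\sA\|$. Choose an eigenpair $(z,v)$, of some wave number $m$, with $\gamma_1:=\re z>\bar\gamma/2$. If $z$ is real, arrange that $\re v\ne0$. If it is not, $v$ and $\bar v$ are linearly independent. In both cases, $\|\re(e^{zt}v)\|_{L^2}\ge C^{-1}e^{\gamma_1t}$.

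Put $v_{10}=v$, $v_{01}=\bar v$ and $v_{00}=0$. For $a+b\ge2$, solve recursively
\[
(az+b\bar z-\cL)v_{ab}=-\PP\sum_{a'+a''=a,\ b'+b''=b}v_{a'b'}\cdot\nabla v_{a''b''}.
\]
The right side lies in $H^\infty$ and has wave number $(a-b)m$. Since $(a+b)\gamma_1>\bar\gamma$, Lemma~\ref{lem:fred} gives a unique solution $v_{ab}\in H^\infty$ of that wave number. It is divergence free, and $v_{ba}=\overline{v_{ab}}$. The real field
\[
u^N=U+\sum_{1\le a+b\le N}e^{(az+b\bar z)t}v_{ab}
\]
solves \eqref{euler} for $t\le0$ up to an error $O(e^{(N+1)\gamma_1t})$ in every $H^s$.

Fix an integer $s\ge3$. Let $u_n$ be the solution of \eqref{euler} with $u_n(-n)=u^N(-n)$, and put $\varrho=u_n-u^N$. The standard energy estimate gives
\[
\frac d{dt}\|\varrho\|_{H^s}\le C_s\big(\|u^N\|_{H^{s+1}}+\|\varrho\|_{H^s}\big)\|\varrho\|_{H^s}+C_{s,N}e^{(N+1)\gamma_1t}.
\]
Choose $N=N_s$, nondecreasing in $s$, so that $N\gamma_1$ exceeds both $C_s(\|U\|_{H^{s+1}}+2)$ and $\|\nabla U\|_{L^\infty}+1$. Then choose $t_s<0$ so that $\|u^N-U\|_{H^{s+1}}\le1$ and $C_{s,N}e^{(N+1)\gamma_1t}<\gamma_1$ for $t\le t_s$. By a continuity argument, $u_n$ exists on $[-n,t_s]$ and satisfies
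\[
\|\varrho(t)\|_{H^s}\le\gamma_1^{-1}C_{s,N}e^{(N+1)\gamma_1t}.
\]
A subsequence converges, as $n\to\infty$, to a solution $u^{(s)}$ on $(-\infty,t_s]$ that obeys the same bound.

The difference $u^{(s)}-u^{(3)}$ is $O(e^{(N_3+1)\gamma_1t})$ in $L^2$. For very negative times, its $L^2$ norm grows at a rate at most $\|\nabla U\|_{L^\infty}+1<N_3\gamma_1$. It therefore vanishes. By persistence of regularity, $u=u^{(3)}$ is smooth up to $t_3$, and for every $s$,
\[
\|u(t)-U-2\re(e^{zt}v)\|_{H^s}\le C_se^{2\gamma_1t},\qquad t\le t_3 .
\]
After a translation of time, this gives \eqref{ancient}.

The solution $u$ is not constant in time, so by uniqueness $u(0)$ is not steady. The images of $U$ under rigid motions are steady, and they form a closed subset of $L^2$. Hence $u(0)$ is at a positive distance $\eta$ from this set. The initial data $u(-t)$ with $t=\gamma_1^{-1}\log(C_s/\delta)$ prove the last assertion.
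\end{proof}

\appendix
\section{A one-dimensional resolvent estimate}\label{app}

The first bound below is of the type established in \cite{LL}. We include a short proof.

\begin{lemma}
Let $b\in\R\setminus\{0\}$ and $d\in\mathbb N$, and let $V$ be comparable to $\min\{1,|\ell|^{2d}\}$. Put $\cT_E=-ibh\partial_\ell^2+V+iE$. Let $X=ih\partial_\ell$, and let $X_\delta$ be a function of $X$ with $|X_\delta|\le\min\{|X|,2\delta\}$. For all $E\in\R$, all small $h,\delta>0$ and all $f\in H^2(\R)$,
\begin{align}
\Big(h^{\frac d{d+1}}+\min\{1,h|E|\}^{\frac d{2d+1}}\Big)\|f\|&\le C\|\cT_Ef\|,\label{A1}\\
\|X_\delta f\|&\le C\Big(\delta^{\frac1{2d+1}}+h^{\frac1{2d+2}}\Big)\|\cT_Ef\| .\label{A2}
\end{align}
\end{lemma}

\begin{proof}
By complex conjugation and a rescaling of $h$, we may take $b=1$. Let $\|f\|=1$, $\mathfrak e=\|\cT_Ef\|$ and $\epsilon=h^{d/(d+1)}$. The real and imaginary parts of $\av{\cT_Ef,f}$ give
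\begin{equation}\label{A3}
\|V^{1/2}f\|^2\le\mathfrak e,\qquad h\|f'\|^2+E\le\mathfrak e .
\end{equation}
Hence, for $0<\eta\le1$,
\begin{equation}\label{A4}
\int_{|\ell|\ge\eta}|f|^2\le C\eta^{-2d}\mathfrak e,\qquad
1\le2\eta\sup_{|\ell|\le\eta}|f|^2+C\eta^{-2d}\mathfrak e .
\end{equation}
The two terms on the left of \eqref{A1} are equal when $|E|=\epsilon$. We distinguish three cases.

If $E\ge\epsilon$, then $\mathfrak e\ge E\ge(hE)^{d/(2d+1)}$.

If $|E|\le\epsilon$, we may assume $\mathfrak e\le\epsilon$. Then $\|f\|_\infty^2\le\|f'\|\le\sqrt2\,h^{-1/(2d+2)}$. Taking $\eta=h^{1/(2d+2)}/8$ in \eqref{A4} gives $\epsilon\le C\mathfrak e$.

If $E=-hk^2\le-\epsilon$ with $k>0$, take $\eta=\min\{1,hk\}^{1/(2d+1)}$. Then $k\eta\ge1$ and $\eta/(hk)\le\eta^{-2d}$. Let $\chi$ be a cutoff at scale $\eta$, equal to $1$ on $[-\eta,\eta]$ and supported in $[-2\eta,2\eta]$. We have
\[
(\partial_\ell^2+k^2)(\chi f)=ih^{-1}\chi(\cT_Ef-Vf)+2(\chi'f)'-\chi''f .
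\]
Convolve with $e^{ik|\ell|}/(2ik)$, integrating the middle term by parts. By \eqref{A3} and \eqref{A4},
\[
\eta^{1/2}\sup_{|\ell|\le\eta}|f|\le\frac{C\eta}{hk}\big(\mathfrak e+\eta^d\mathfrak e^{1/2}\big)+C\eta^{-d}\mathfrak e^{1/2}
\le C\big(\eta^{-2d}\mathfrak e+(\eta^{-2d}\mathfrak e)^{1/2}\big).
\]
With \eqref{A4}, this gives $\eta^{2d}\le C\mathfrak e$ and completes the proof of \eqref{A1}.

Finally, \eqref{A3} gives $\|Xf\|^2\le h|E|+h\mathfrak e$. Therefore
\[
\|X_\delta f\|\le\min\{2\delta,\sqrt{h|E|}\}+\sqrt{h\mathfrak e}
\le C\delta^{\frac1{2d+1}}\min\{1,h|E|\}^{\frac d{2d+1}}+\sqrt{h\mathfrak e},
\]
and \eqref{A2} follows from \eqref{A1}.
\end{proof}

\end{document}
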